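\documentclass[12pt]{article}
\usepackage{fullpage}
\usepackage{amsthm,amsmath,amsfonts,amssymb}

\newcommand{\bN}{\mathbb{N}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\pbM}{\mathfrak{M}}
\newcommand{\pbZ}{\mathfrak{Z}}
\newcommand{\pbR}{\mathfrak{R}}
\newcommand{\calx}{\mathcal{X}}
\newcommand{\rmt}{\mathrm{t}}
\newcommand{\newU}{\mathbf{U}}
\newcommand{\oldU}{\mathrm{U}}
\DeclareMathOperator{\Odd}{Odd}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\title{Mortality Is Undecidable for Two $4\times4$ Integer Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\sloppy

\begin{abstract}
Given at most $k$ integer matrices of size $d$-by-$d$, the Mortality problem $M^d(k)$ asks whether some product of them is zero. The problems $Z^d(k)$ and $R^d(k)$ ask whether some product has a zero in its left-upper corner and in its right-upper corner, respectively.

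We prove that $M^4(2)$ and $R^3(2)$ are undecidable. The smallest dimensions that the literature provides for two matrices are $12$ and $8$. The undecidability of $Z^3(2)$ and $M^3(3)$ is obtained along the way. Consequently, among all the problems $M^d(k)$, $Z^d(k)$, and $R^d(k)$ with $d\ge3$ and $k\ge2$, only $M^3(2)$ remains open.
\end{abstract}

\section{Introduction}

\subsection{Notation and definitions}

Reductions are Turing reductions, and $\bN=\{0,1,2,\dots\}$.

\subsubsection{Matrices and words}

Matrices act on row vectors. The identity matrix is denoted $I$, zero matrices are denoted $O$, and $\calx^+$ is the set of non-empty products of elements of $\calx$.

Let $X$ and $Y$ be square matrices of the same size. We use the same symbol for a word over $\{X,Y\}$ and for the corresponding product. A word is \emph{reduced} if it has no factor $YY$. It is \emph{admissible} if it is reduced and both begins and ends with $X$.

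\subsubsection{Binary expansions}

Let $\bZ_2$ be the ring of $2$-adic integers and let $v$ be the $2$-adic valuation. Each $n\in\bZ_2$ can be written uniquely as $n=\sum_j2^{q_j}$ with $0\le q_0<q_1<\cdots$. The sum is finite exactly when $n\in\bN$. We say that $n$ has a \emph{one} of \emph{index} $j$ in \emph{position} $q_j$, and we put
\[
\Odd(n)=\{j: q_j\text{ is odd}\}.
\]
We call $n$ \emph{sparse} if $q_{j+1}-q_j\ge3$ for all $j$.

\subsection{Problems}

We follow the notation of Cassaigne, Halava, Harju, and Nicolas \cite{CHHN}. In each of the following problems, the input includes a set $\calx\subseteq\bQ^{d\times d}$ with at most $k$ elements.
\begin{itemize}
\item \emph{Mortality}, $\pbM^d(k)$: does $\calx^+$ contain $O$? If so, $\calx$ is called \emph{mortal}.
\item \emph{Zero Reachability}, $\pbZ^d(k)$: given also $L\in\bQ^{1\times d}$ and $C\in\bQ^{d\times1}$, is $LWC=0$ for some $W\in\calx^+$?
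\item \emph{Zero in the Right-Upper Corner}, $\pbR^d(k)$: is the $(1,d)$ entry of some $W\in\calx^+$ zero?
\end{itemize}
Clearing denominators does not change the answers, so all our results hold for integer matrices. Zero in the Left-Upper Corner is equivalent to $\pbZ^d(k)$ \cite[Proposition~2]{CHHN}.

\subsection{Organization of the paper}

Section~\ref{sec:general} collects reductions that hold in every dimension. The main one builds a pair of $(d+1)$-by-$(d+1)$ matrices that can be mortal only if a given instance of $\pbZ^d(2)$ has a solution. In Section~\ref{sec:three}, we encode the halting problem in an equation on binary expansions, and deduce that $\pbZ^3(2)$ and $\pbR^3(2)$ are undecidable. In Section~\ref{sec:four}, we show that the pair built from our instances is indeed mortal when the machine halts. This gives the main result:

\begin{theorem}\label{th:M}
$\pbM^4(2)$ is undecidable.
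\end{theorem}

Section~\ref{sec:open} describes the cases that we leave open.

\subsection{Contribution}

Paterson \cite{Paterson} proved that mortality is undecidable in dimension $3$. The bounds $\pbM^3(6)$, $\pbM^5(4)$, $\pbM^9(3)$, and $\pbM^{15}(2)$ were derived in \cite{CHHN} from the generalized Post correspondence problem. The Post correspondence problem was shown to be undecidable for five pairs of words by Neary \cite{Neary}, and recently for four pairs by Halava and Salo \cite{HS}. Feeding the latter result into the reductions of \cite[Sections~3 and~4]{CHHN} gives the best published bounds in dimension at least $3$ that we know of. They are listed in Table~\ref{tab:prev}. In dimension $2$, the problem $\pbM^2(2)$ is decidable \cite{BB}, whereas Quartz, Shevchenko, De Sterck, and Liu \cite{QSDL} proved that $\pbM^2(5799)$ is undecidable.

Theorem~\ref{th:M}, together with Theorems~\ref{th:Z} and~\ref{th:R} and Proposition~\ref{prop:known} below, yields:

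\begin{corollary}
Let $d\ge3$ and $k\ge2$. Then $\pbZ^d(k)$ and $\pbR^d(k)$ are undecidable. If $(d,k)\ne(3,2)$, then $\pbM^d(k)$ is undecidable too.
\end{corollary}

Table~\ref{tab:mort} shows the resulting picture for mortality. There, $\mathrm D$ means decidable, $?$ means open, $\oldU$ means undecidable by earlier work, and $\newU$ means undecidable by the present paper.

\begin{table}[ht]
\centering
\begin{tabular}{|l|l|}
\hline
Undecidable by \cite{CHHN,HS} & Undecidable by this paper\\
\hline
$\pbM^3(5)$, $\pbM^5(4)$, $\pbM^6(3)$, $\pbM^{12}(2)$ & $\pbM^3(3)$, $\pbM^4(2)$\\
$\pbZ^3(4)$, $\pbZ^5(3)$, $\pbZ^7(2)$ & $\pbZ^3(2)$\\
$\pbR^3(4)$, $\pbR^6(3)$, $\pbR^8(2)$ & $\pbR^3(2)$\\
\hline
\end{tabular}
\caption{\label{tab:prev}Earlier and new bounds in dimension at least $3$.}
\end{table}

\begin{table}[ht]
\[
\begin{array}{c|cccc}
 & k=2 & k=3 & k=4 & k=5\\
\hline
d=2 & \mathrm D & ? & ? & ?\\
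d=3 & ? & \newU & \newU & \oldU\\
d=4 & \newU & \newU & \newU & \oldU\\
d=5 & \newU & \newU & \oldU & \oldU\\
6\le d\le11 & \newU & \oldU & \oldU & \oldU\\
d\ge12 & \oldU & \oldU & \oldU & \oldU
\end{array}
\]
\caption{\label{tab:mort}The status of $\pbM^d(k)$.}
\end{table}

Our proofs start directly from the halting problem, but several ingredients have precedents. Section~\ref{sec:pair} uses a variant of Wang's lag systems \cite{Wang}. Storing a whole program in one long word, copies of which are appended during the computation, is the principle of the binary tag systems of \cite{Neary,HS}. A $p$-adic valuation serves as a permanent record of an error in \cite{QSDL}, as it does in our Lemma~\ref{lem:error}. The signed digits of Section~\ref{sec:bounds} are those of Booth \cite{Booth}.

\section{General results}\label{sec:general}

We need two known reductions.

\begin{proposition}[{\cite[Propositions~4 and~6]{CHHN}}]\label{prop:known}
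$\pbZ^d(k)$ reduces to $\pbM^d(k+1)$. Moreover, each of $\pbM^d(k)$, $\pbZ^d(k)$, and $\pbR^d(k)$ reduces to the same problem with $d+1$ in place of $d$.
\end{proposition}

The next observation is also made in \cite[Section~2]{CHHN}.

\begin{lemma}\label{lem:corner}
The restriction of $\pbZ^d(k)$ to the instances with $L\ne O$, $C\ne O$, and $LC=0$ reduces to $\pbR^d(k)$.
\end{lemma}

\begin{proof}
Compute a basis $C_1,\dots,C_d$ of $\bQ^{d\times1}$ with $LC_1=1$, $LC_i=0$ for $i\ge2$, and $C_d=C$. Let $Q$ be the matrix with these columns. For every $W$, the $(1,d)$ entry of $Q^{-1}WQ$ is $LWC$.
\end{proof}

The usual reduction to mortality adjoins the rank-one matrix $CL$, which costs one generator. We spend one dimension instead. This lets a projection of rank $d-1$ appear whenever one of the two generators is used twice in a row.

\begin{proposition}\label{prop:embed}
Let $d\ge2$, let $X,Y\in\bQ^{d\times d}$ be non-singular, and let $L\in\bQ^{1\times d}$ and $C\in\bQ^{d\times1}$. Assume that $LY^{-1}C$ and $D=LY^{-2}C$ are non-zero. Put $\ell=D^{-1}LY^{-1}$, $c=Y^{-1}C$, and
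\[
A=\begin{pmatrix}I\\O\end{pmatrix}X^{-1}\begin{pmatrix}I&O\end{pmatrix},\qquad
B=\begin{pmatrix}I\\-\ell\end{pmatrix}Y^{-1}\begin{pmatrix}I&c\end{pmatrix},
\]
so that $A$ and $B$ are $(d+1)$-by-$(d+1)$ matrices. Put also
\[
K=Y^{-2}-D^{-1}Y^{-2}CLY^{-2}.
\]
\begin{enumerate}
\item If $\{A,B\}$ is mortal, then $LuC=0$ for some admissible word $u$.
\item If $Ku_1^{-1}Ku_2^{-1}\cdots Ku_r^{-1}K=O$ for some admissible words $u_1,\dots,u_r$, then $\{A,B\}$ is mortal.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $\Pi=I-c\ell$. Since $\ell c=1$, the map $x\mapsto x\Pi$ is the projection onto the hyperplane $V=\{x:xc=0\}$ along the line $\bQ\ell$.

Expand a product of $A$'s and $B$'s. The two rectangular factors that meet between consecutive letters multiply to $\Pi$ if both letters are $B$, and to $I$ otherwise. The leftmost rectangular factor has a left inverse and the rightmost one has a right inverse. Hence the product is zero if, and only if, its \emph{core} is zero. Here the core is obtained by replacing $A$ with $X^{-1}$, replacing $B$ with $Y^{-1}$, and inserting $\Pi$ between any two consecutive factors $Y^{-1}$.

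The core of $BB$ is $Y^{-1}\Pi Y^{-1}=K$. The product in the second assertion is therefore a core, which proves that assertion.

Now assume that $LuC\ne0$ for every admissible $u$. Write a core as $W_0\Pi W_1\Pi\cdots\Pi W_r$, where the $W_i$ are products of $X^{-1}$ and $Y^{-1}$. Let $0<i<r$. Then $W_i^{-1}$ is either $Y$, or $YuY$ with $u$ admissible. Accordingly, $\ell W_i^{-1}c$ equals $D^{-1}LY^{-1}C$ or $D^{-1}LuC$, so it is non-zero. This means that $\ell\notin VW_i$, and thus $x\mapsto xW_i\Pi$ maps $V$ bijectively onto $V$. Every core therefore has rank at least $d-1$, and $\{A,B\}$ is not mortal.
\end{proof}

A solution of $LuC=0$ only produces a product of rank $d-2$. For $d=3$, it remains to go from rank one to rank zero, which is the purpose of Section~\ref{sec:four}.

\section{Three-by-three matrices}\label{sec:three}

In this section, we pass from Turing machines to a rewriting process, then to an equation in one integer unknown, and finally to two $3$-by-$3$ matrices.

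\subsection{Pair systems}\label{sec:pair}

A \emph{pair system} consists of an alphabet $\Sigma$, a map $\varphi\colon\Sigma\times\Sigma\to\Sigma\cup\Sigma^2$, and a word $w$ over $\Sigma$ of length at least $4$. Put
\[
\Phi(x_0x_1\cdots x_m)=\varphi(x_0,x_1)\,\varphi(x_1,x_2)\cdots\varphi(x_{m-1},x_m).
\]
In particular, $\Phi$ sends the words of length at most $1$ to the empty word. The \emph{orbit} of the system is the sequence $w,\Phi(w),\Phi^2(w),\dots$. The system \emph{vanishes} if its orbit contains the empty word. It is \emph{proper} if the following conditions hold:
\begin{enumerate}
\item[(P1)] in each word of the orbit, adjacent letters are distinct;
\item[(P2)] no word of the orbit has a factor $xyz$ such that $\varphi(x,y)$ and $\varphi(y,z)$ both have length $2$;
\item[(P3)] if the system does not vanish, then all words of the orbit have length at least $4$.
\end{enumerate}

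\begin{lemma}\label{lem:pair}
No algorithm decides whether a given proper pair system vanishes.
\end{lemma}

\begin{proof}
Consider a deterministic Turing machine with tape cells $1,2,\dots$, started on cell $1$ of a blank tape. Halting remains undecidable if the machine never leaves the tape, stops only in a designated halting state, and enters that state only on cell $1$.

Describe a cell by its tape symbol, the parity of its number, and the current state if it carries the head. Let $\Gamma$ consist of these descriptions and an end marker $\#$. Let $\psi(x,y,z)$ be the description, one step later, of a cell $y$ with neighbours $x$ and $z$. Here $\#$ counts as a cell without the head, and a halted head does nothing. Let $\Sigma$ consist of $\Gamma$ and new letters $[x,y]$ for $x,y\in\Gamma$. Define $\varphi$ as follows.
\begin{itemize}
\item For $x,y\in\Gamma$, put $\varphi(x,y)=[x,y]$, with one exception. If $x$ carries the head, then $\varphi(x,\#)=[x,x'][x',\#]$, where $x'$ is the blank cell without the head whose parity is opposite to that of $x$.
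\item For $y\ne\#$ and $(x,z)\ne(\#,\#)$, let $\varphi([x,y],[y,z])$ be $\psi(x,y,z)$, preceded by $\#$ if $x=\#$ and followed by $\#$ if $z=\#$, again with one exception. If $x=\#$ and $y$ carries the halting state, then the value is the single letter obtained from $y$ by removing the head.
\end{itemize}
The other values of $\varphi$ are arbitrary. Let $w=\#a_1a_2a_3\#$, where the $a_i$ describe the first three cells at the start.

Until the machine halts, $\Phi^2$ turns the description $\#a_1\cdots a_m\#$ of a configuration into that of the next one, adding a cell when the head is on $a_m$. A halting configuration is turned into a word $a_1\cdots a_m\#$ with neither head nor left marker. From then on, $\Phi^2$ deletes the first letter until $a_m\#$ is reached, and $\Phi^2(a_m\#)$ is empty. So the system vanishes if, and only if, the machine halts.

The parities ensure (P1). Two images of length $2$ arise from the same word only at the two ends of $[\#,a_1]\cdots[a_m,\#]$, where $m\ge3$. This gives (P2). Condition (P3) is clear.
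\end{proof}

For the rest of the paper, fix a proper pair system. All constants and matrices defined from it below are computable.

\subsection{An equation on binary expansions}

We encode the rule $\varphi$ in an integer $P$ whose ones are all in even positions. When shifted copies of $P$ are added, two ones may collide and produce a one in an odd position. We arrange that if the shifts encode a word, then the \emph{indices} of the collisions encode its image under $\Phi$.

Give each letter occurring in the orbit a \emph{type}. The letters of $w$, and the values of $\varphi$ of length $1$, have type $0$. In a value of $\varphi$ of length $2$, the first letter has type $1$ and the second has type $2$. We regard the words of the orbit as words over $\Theta=\Sigma\times\{0,1,2\}$, and $\varphi$ ignores the types of its arguments. A \emph{link} is a pair $(x,y)$ of distinct elements of $\Theta$ whose types are $(0,0)$, $(0,1)$, $(1,2)$, or $(2,0)$. By (P1) and (P2), adjacent letters in a word of the orbit always form a link.

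Write $\Theta=\{\theta_1,\dots,\theta_r\}$, and put $\nu(\theta_i)=3\cdot2^i$ and $U=6\cdot2^r$. Define $\pi(x)$ and $\eta(x)$ by
\[
\begin{array}{c|ccc}
\text{type of }x&0&1&2\\
\hline
\pi(x)&9U+\nu(x)&3U+\nu(x)&15U+\nu(x)\\
\eta(x)&18U-1&0&18U-2
\end{array}
\]
and define the \emph{gap} of a link by
\begin{equation}\label{eq:gap}
\delta(x,y)=\eta(x)-\pi(x)+\pi(y).
\end{equation}
For the four kinds of links, $\delta(x,y)$ equals $\nu(y)-\nu(x)$ plus, respectively,
\[
18U-1,\qquad12U-1,\qquad12U,\qquad12U-2.
\]
As $|\nu(y)-\nu(x)|<U/2$, all gaps lie strictly between $10U$ and $20U$. Furthermore, distinct links have distinct gaps. Indeed, the size of the gap and its residue modulo $3$ determine the kind of the link, and a non-zero difference $2^i-2^j$ determines $(i,j)$.

For each link $\alpha$, let $\kappa(\alpha)$ be the sum of the lengths $|\varphi(\alpha')|$ over the links $\alpha'$ with $\delta(\alpha')<\delta(\alpha)$. Let $T$ be the same sum over all links, so that $\kappa(\alpha)\le T\le2r^2\le U$. Put $N=108U$, $M=2^N=64^{18U}$, and
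\begin{equation}\label{eq:P}
P=\sum_{i=0}^{18U-T-1}64^i\;+\;\sum_{\alpha}\ \sum_{y\text{ a letter of }\varphi(\alpha)}M^{\delta(\alpha)}\,64^{\pi(y)-\kappa(\alpha)}.
\end{equation}
We call the $18U-T$ terms of the first sum \emph{low}, and the $T$ terms of the second sum \emph{high}. Note that
\begin{equation}\label{eq:range}
0\le\pi(y)-\kappa(\alpha)<18U-T.
\end{equation}
The terms are thus distinct powers of $64$, and $P$ is odd.

A \emph{chain} for a non-empty word $x_0\cdots x_m$ of the orbit is a set $\{k_0<\dots<k_m\}\subseteq\bN$ such that $k_i-k_{i-1}=\delta(x_{i-1},x_i)$ for $1\le i\le m$. A set $S\subseteq\bN$ \emph{encodes} a finite or infinite list $(w_1,w_2,\dots)$ of such words if it is a union of chains for $w_1,w_2,\dots$, each beginning at least $20U$ after the end of the preceding one. Put
\[
n(S)=P\sum_{k\in S}M^k\in\bZ_2,\qquad S'=\Odd(n(S)).
\]

\begin{lemma}\label{lem:step}
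Let $S$ encode $(w_1,w_2,\dots)$.
\begin{enumerate}
\item Consecutive ones of $n(S)$ are at least $5$ positions apart, and $n(S)\in\bN$ if, and only if, $S$ is finite.
\item The set $S'$ encodes $(\Phi(w_1),\Phi(w_2),\dots)$, where empty words are omitted.
\item The chain for $\Phi(w_i)$ in $S'$ depends only on $w_1,\dots,w_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $S=\{k_0<k_1<\cdots\}$, and note that $k_i-k_{i-1}>10U$. Say that a term $M^k64^j$ with $0\le j<18U$ lies in \emph{block} $k$. Expand $n(S)$ by means of \eqref{eq:P} and sort the terms into groups. \emph{Group $0$} consists of the low terms of $M^{k_0}P$. For $i\ge1$, \emph{group $i$} consists of the high terms of $M^{k_{i-1}}P$ and the low terms of $M^{k_i}P$. If $S$ is finite, then the remaining high terms form a last group.

For $i\ge1$, the terms of group $i$ lie in blocks $k$ with
\begin{equation}\label{eq:blocks}
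k_{i-1}+10U<k\le k_i+10U.
\end{equation}
The upper bound also holds for group $0$, and the lower bound for the last group. So the groups occupy disjoint ranges of blocks, in increasing order. A power of $64$ occurs at most twice, and if it occurs twice, then it does so as a low and a high term of the same group. A power that occurs once gives a one in a position $\equiv0\pmod6$. A power that occurs twice gives a one in a position $\equiv1\pmod6$. The first assertion follows.

Group $0$ gives $18U-T$ ones, all in even positions. The last group gives no one in an odd position either. If $i\ge1$ and $k_i$ begins a chain, then $k_i-k_{i-1}\ge20U$, so group $i$ gives $18U$ ones, all in even positions.

Otherwise, $k_i-k_{i-1}=\delta(\alpha)$, where $\alpha$ is the corresponding pair of adjacent letters. Exactly $\kappa(\alpha)$ high terms of group $i$ lie before block $k_i$. Those in block $k_i$ are the terms $M^{k_i}64^{\pi(y)-\kappa(\alpha)}$, where $y$ is a letter of $\varphi(\alpha)$. By \eqref{eq:range}, each of them coincides with a low term. Hence group $i$ gives $18U-|\varphi(\alpha)|$ ones. If they are numbered from $0$, then those in odd positions have the numbers
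\[
\kappa(\alpha)+\bigl(\pi(y)-\kappa(\alpha)\bigr)=\pi(y),\qquad y\text{ a letter of }\varphi(\alpha).
\]

The elements of $S'$ thus correspond, in order, to the letters of $\Phi(w_1),\Phi(w_2),\dots$. The element corresponding to a letter $y$ is $\pi(y)$ plus the number of ones in all earlier groups. This proves the third assertion.

Let $x$ and $y$ be adjacent letters of some $\Phi(w_j)$. If $x$ has type $1$, then they come from the same group. Otherwise they come from consecutive groups, the first of which gives $\eta(x)$ ones. In both cases, the corresponding elements of $S'$ differ by $\delta(x,y)$, according to \eqref{eq:gap}. Finally, letters of different words $\Phi(w_j)$ are separated by a whole group of $18U$ ones. Since $\pi\ge3U$, the corresponding elements of $S'$ differ by at least $21U$.
\end{proof}

Let $S_w$ be the chain for $w$ with least element $1$. Put
\[
e=30U+\max S_w,\qquad E=M^e,\qquad z=E\sum_{k\in S_w}M^k,
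\]
and, for $n\in\bZ_2$,
\[
\gamma(n)=\sum_{j\in\Odd(n)}M^j.
\]
Our equation is
\begin{equation}\label{eq:main}
n=P\bigl(z+E^3\gamma(n)\bigr).
\end{equation}
All its solutions are multiples of $E$. The numbers $n_-$ and $n_+$ in the next lemma are needed only in Section~\ref{sec:four}.

\begin{lemma}\label{lem:equation}\mbox{}
\begin{enumerate}
\item If the system vanishes, then \eqref{eq:main} has a sparse solution $n\in\bN$. Moreover, there are even sparse numbers $n_-,n_+\in\bN$ such that
\[
n_\pm=P\bigl(z+E^{\pm1}z+E^3\gamma(n_\pm)\bigr)\qquad\text{and}\qquad\gamma(n_-)=\gamma(n_+)>0.
\]
\item If the system does not vanish, then \eqref{eq:main} has a solution $n=\sum_{j\ge0}2^{q_j}\in\bZ_2\setminus\bN$ such that $q_{j+1}-q_j\ge5$ and $q_j+10\le v(E^3M^j)$ for every $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $S_0$ be one of the three sets
\[
e+S_w,\qquad S_w\cup(e+S_w),\qquad(e+S_w)\cup(2e+S_w).
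\]
The first encodes $(w)$ and the other two encode $(w,w)$. In each case, $\max S_0\le3e-30U$. Define
\[
S_{t+1}=S_0\cup(3e+S_t').
\]
By Lemma~\ref{lem:step} and induction, $S_t$ encodes the list of the non-empty words among $w,\Phi(w),\dots,\Phi^t(w)$, each taken once in the first case and twice in the other two. The third assertion of that lemma shows that $S_t$ is an initial segment of $S_{t+1}$. It also shows that $S=\bigcup_tS_t$ satisfies $S=S_0\cup(3e+S')$. Therefore,
\[
n(S)=P\Bigl(\sum_{k\in S_0}M^k+E^3\gamma(n(S))\Bigr).
\]

If the system vanishes, then $S$ is finite, and the three choices of $S_0$ give $n$, $n_-$, and $n_+$. These are even because $0\notin S$. For the last two choices, the sets $S$ encode the same list. They thus have the same $S'$, which is non-empty because $\Phi(w)$ is non-empty.

Assume now that the system does not vanish, and take $S_0=e+S_w$. Then $S=\{k_0<k_1<\cdots\}$ is infinite, and only the last inequality remains to be proved. Suppose that the one of index $j$ in $n(S)$ comes from group $i$. We claim that
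\begin{equation}\label{eq:ahead}
k_i\le3e+j-30U.
\end{equation}
This is clear if $k_i\in S_0$. Otherwise, let $k_a,\dots,k_{a+m}$ be the chain preceding that of $k_i$, and write $i=a+m+1+t$ with $t\ge0$. By (P3), we have $m\ge3$. The chain of $k_i$ is produced by the groups $a+1,\dots,a+m$, each of which contributes at least one element. So $k_i-3e$ is the index of a one from a group numbered at most $a+1+t\le i-3$. The groups $i-2$ and $i-1$ give at least $17U$ ones each. Hence $j\ge k_i-3e+34U$, which proves \eqref{eq:ahead}.

By \eqref{eq:blocks} and \eqref{eq:ahead}, the one of index $j$ lies in a block numbered at most $3e+j-20U$. Thus $q_j+10\le N(3e+j)=v(E^3M^j)$.
\end{proof}

\subsection{Undecidability bounds}\label{sec:bounds}

Put $b=2^{N/2}$, so that $b^2=M$, and put
\[
D=3Pz,\qquad\sigma=\frac{3PE^3}{M-1}.
\]
Note that $v(\sigma)=v(E^3)$. Our matrices are
\begin{equation}\label{eq:XY}
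X=\begin{pmatrix}1&0&0\\0&2&0\\-1&0&-1\end{pmatrix},\quad
Y=\begin{pmatrix}1&0&0\\1&-1&0\\0&0&b\end{pmatrix},\quad
L=\begin{pmatrix}D&1&\sigma\end{pmatrix},\quad
C=\begin{pmatrix}1\\0\\0\end{pmatrix}.
\end{equation}

Let $u$ be a reduced word with $\lambda$ letters $X$ and $m$ letters $Y$. The \emph{mark} of an occurrence of $Y$ is the number of $X$'s before it. The marks form a sequence $0\le p_0<\dots<p_{m-1}\le\lambda$, and every such sequence comes from a reduced word. Let $\epsilon(p)\in\{0,1\}$ be the residue of $p$ modulo $2$, and put
\[
f(u)=\sum_{k<m}(-1)^k2^{p_k},\qquad
h(u)=(b-1)\sum_{k<m}\epsilon(p_k)b^k-\epsilon(\lambda)b^m.
\]
Then
\begin{equation}\label{eq:word}
u=\begin{pmatrix}1&0&0\\f(u)&(-1)^m2^\lambda&0\\h(u)&0&(-1)^\lambda b^m\end{pmatrix}.
\end{equation}
This follows by induction on the length of $u$. Appending $X$ preserves $f$ and adds $-(-1)^\lambda b^m$ to $h$, while appending $Y$ preserves $h$ and adds $(-1)^m2^\lambda$ to $f$.

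The \emph{marks} of a sparse number $n=\sum_j2^{q_j}$ are the integers
\[
q_0<q_0+2<q_1<q_1+2<\cdots.
\]
A reduced word $u$ \emph{represents} a sparse $n\in\bN$ if it has the same marks as $n$, ends with $X$, and has an even number of $X$'s. Such words exist, and they are admissible when $n$ is even. Since $2^q-2^{q+2}=-3\cdot2^q$ and $(b-1)(b^{2j}+b^{2j+1})=(M-1)M^j$, they satisfy
\begin{equation}\label{eq:rep}
f(u)=-3n,\qquad h(u)=(M-1)\gamma(n).
\end{equation}

\begin{lemma}\label{lem:error}
Let $\Delta,s\in\bZ_2$. Let $n=\sum_{j\ge0}2^{q_j}\in\bZ_2\setminus\bN$ be sparse, with marks $p_0^*<p_1^*<\cdots$. Assume that
\[
\Delta-3n+(M-1)s\gamma(n)=0\qquad\text{and}\qquad v(sM^j)\ge q_j+10\ \text{ for all }j.
\]
Then $v(sb^k)\ge p_k^*+8$ for all $k$. Moreover, let $u$ be a reduced word with marks $p_0<\dots<p_{m-1}$, and put $\Delta_u=\Delta+f(u)+sh(u)$. Then one of the following holds:
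\begin{enumerate}
\item[(a)] $m\ge1$, $v(\Delta_u)\le p_{m-1}$, and $v(\Delta_u)<v(sb^m)$;
\item[(b)] $\Delta_u\equiv-\sum_{k\ge m}(-1)^k2^{p_k^*}\pmod{2^{p_m^*+8}}$.
\end{enumerate}
In particular, $\Delta_u\ne0$.
\end{lemma}

\begin{proof}
For $k\in\{2j,2j+1\}$, we have $v(sb^k)\ge v(sM^j)\ge q_j+10\ge p_k^*+8$. Put
\[
f^*=\sum_{k\ge0}(-1)^k2^{p_k^*},\qquad h^*=(b-1)\sum_{k\ge0}\epsilon(p_k^*)b^k.
\]
As in \eqref{eq:rep}, we have $f^*=-3n$ and $h^*=(M-1)\gamma(n)$. Hence
\[
\Delta_u=\bigl(f(u)-f^*\bigr)+s\bigl(h(u)-h^*\bigr).
\]
If $p_k=p_k^*$ for all $k<m$, then $h(u)-h^*$ is a multiple of $b^m$, and (b) holds. Otherwise, let $k$ be least with $p_k\ne p_k^*$. Then $f(u)-f^*$ has valuation $\min(p_k,p_k^*)$. The other summand is a multiple of $sb^k$, so its valuation is larger. Thus $v(\Delta_u)=\min(p_k,p_k^*)$, and (a) holds.
\end{proof}

\begin{lemma}\label{lem:zero}
If the system vanishes, then $LuC=0$ for some admissible word $u$. If it does not, then $LuC\ne0$ for every reduced word $u$.
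\end{lemma}

\begin{proof}
By \eqref{eq:word}, $LuC=D+f(u)+\sigma h(u)$. For every $n\in\bZ_2$, we have
\[
D-3n+(M-1)\sigma\gamma(n)=3\bigl(P(z+E^3\gamma(n))-n\bigr).
\]
Let $n$ be the solution of \eqref{eq:main} given by Lemma~\ref{lem:equation}. If the system vanishes, take a word that represents $n$ and use \eqref{eq:rep}. If it does not, apply Lemma~\ref{lem:error} with $\Delta=D$ and $s=\sigma$.
\end{proof}

\begin{theorem}\label{th:Z}
$\pbZ^3(2)$ is undecidable.
\end{theorem}

\begin{proof}
The words in $\{X,YX\}^+$ are exactly the reduced words that end with $X$. By Lemma~\ref{lem:zero}, $(L,C,\{X,YX\})$ is a yes-instance if, and only if, the system vanishes. Lemma~\ref{lem:pair} concludes the proof.
\end{proof}

For the right-upper corner, the empty word must give the value zero without causing any other spurious zero. To achieve this, we start the solution with a pattern of marks that occurs nowhere else in it.

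\begin{theorem}\label{th:R}
$\pbR^3(2)$ is undecidable.
\end{theorem}

\begin{proof}
Let $J$ be a power of $4$ with $J>4(17+Pz+PE^3)$. Put
\[
\Delta=D+51,\qquad s=\frac{\sigma}{M^2},\qquad\rho=\frac{\Delta}{J-1},
\]
and
\[
L'=\begin{pmatrix}\Delta&1&s\end{pmatrix},\qquad C'=\begin{pmatrix}1&\rho&-J\rho/s\end{pmatrix}^\rmt.
\]
Then $L'C'=0$. By Lemmas~\ref{lem:corner} and~\ref{lem:pair}, it suffices to show that $L'uC'=0$ for some $u\in\{X,YX\}^+$ if, and only if, the system vanishes. With the notation of \eqref{eq:word},
\begin{equation}\label{eq:R}
L'uC'=\bigl(\Delta+f(u)+sh(u)\bigr)+(-1)^m2^\lambda\rho-(-1)^\lambda b^mJ\rho.
\end{equation}

Let $n$ be the solution of \eqref{eq:main} given by Lemma~\ref{lem:equation}, and put $\tilde n=n+17$. Since $E$ divides $n$, this adds two ones, in positions $0$ and $4$, well below all the others. So $\tilde n$ is sparse, $\gamma(\tilde n)=M^2\gamma(n)$, and
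\begin{equation}\label{eq:tilde}
\Delta-3\tilde n+(M-1)s\gamma(\tilde n)=0.
\end{equation}

First, assume that the system vanishes. Let $m$ be the number of marks of $\tilde n$, which is even. Define the even integer $\lambda$ by $2^\lambda=Jb^m$. Since $\gamma(n)<b^m$, Equation~\eqref{eq:main} gives $4\tilde n<2^\lambda$, so all marks of $\tilde n$ are less than $\lambda$. Hence some word $u$ with exactly $\lambda$ letters $X$ represents $\tilde n$. By \eqref{eq:rep}, \eqref{eq:R}, and \eqref{eq:tilde}, we have $L'uC'=0$.

Second, assume that the system does not vanish. Then Lemma~\ref{lem:error} applies to $\Delta$, $s$, and $\tilde n$. Indeed, the indices of the ones of $n$ have increased by $2$, which compensates for the division of $\sigma$ by $M^2$, and the two new ones only require $v(s)\ge14$. Note also that $v(J)\ge v(s)$, and that
\[
\rho\equiv-51=1-2^2+2^4-2^6\pmod{2^8}.
\]
Let $u\in\{X,YX\}^+$. Then $\lambda\ge1$, and all marks of $u$ are less than $\lambda$. In case (a) of Lemma~\ref{lem:error}, the first of the three summands in \eqref{eq:R} has smaller valuation than the other two, so $L'uC'\ne0$. In case (b), the equality $L'uC'=0$ would imply
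\[
\sum_{i\ge0}(-1)^i2^{p^*_{m+i}}\equiv2^\lambda\rho\pmod{2^{p_m^*+8}}.
\]
Comparing valuations gives $p_m^*=\lambda$, and then successively $p^*_{m+1}=\lambda+2$, $p^*_{m+2}=\lambda+4$, and $p^*_{m+3}=\lambda+6$. However, the marks of $\tilde n$ begin with $0,2,4,6$, after which their differences are alternately at least $3$ and equal to $2$. This forces $\lambda=0$, a contradiction.
\end{proof}

\section{Four-by-four matrices}\label{sec:four}

In this section, we prove Theorem~\ref{th:M}. Let $X$, $Y$, $L$, and $C$ be as in \eqref{eq:XY}. Since $Y^2=\operatorname{diag}(1,1,M)$, we have $LY^{-2}C=D$ and $LY^{-1}C=D+1$. Both numbers are non-zero, so Proposition~\ref{prop:embed} provides two $4$-by-$4$ matrices $A$ and $B$, together with a matrix $K$. The latter acts by
\begin{equation}\label{eq:K}
(x_1,x_2,x_3)K=\Bigl(0,\ x_2-\frac{x_1}{D},\ \frac1M\Bigl(x_3-\frac{\sigma x_1}{D}\Bigr)\Bigr).
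\end{equation}
Identify the row $(0,x,\sigma y/M)$ with $(x,y)\in\bQ^2$. For each admissible word $u$, right multiplication by $u^{-1}K$ is then a linear map of $\bQ^2$. Call a linear map of $\bQ^2$ \emph{available} if it is a non-zero scalar multiple of a composition of such maps. All rows of $K$ have first entry zero. So, by the second assertion of Proposition~\ref{prop:embed}, $\{A,B\}$ is mortal as soon as the zero map is available.

For an admissible word $u$, put
\[
F_u=\frac{f(u)}D,\qquad H_u=\frac{\sigma h(u)}D,\qquad
G_u(x,y)=(x,y)+(F_ux+H_uy)(1,1).
\]

\begin{lemma}\label{lem:available}
The map $(x,y)\mapsto(4^jx,y)$ is available for every $j\in\bZ$. The map $G_u$ is available for every admissible word $u$ with an even number of $X$'s and an even number of $Y$'s.
\end{lemma}

\begin{proof}
Let $u$ be admissible, with $\lambda$ and $m$ even. Put $x'=2^{-\lambda}x$ and $y'=b^{-m}M^{-1}y$. By \eqref{eq:word},
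\[
(0,x,\sigma y/M)\,u^{-1}=\bigl(-D(F_ux'+H_uy'),\ x',\ \sigma y'\bigr).
\]
By \eqref{eq:K}, the matrix $u^{-1}K$ therefore acts as
\begin{equation}\label{eq:action}
(x,y)\longmapsto G_u\bigl(2^{-\lambda}x,\ b^{-m}M^{-1}y\bigr).
\end{equation}
For $u=X^{2i}$ with $i\ge1$, the map $G_u$ is the identity, so \eqref{eq:action} is a scalar multiple of $(x,y)\mapsto(4^{-i}Mx,y)$. Suitable choices of $i$ give the factors $4$ and $1/4$, which proves the first assertion. The second follows from the first and \eqref{eq:action}, because $2^\lambda$ and $b^mM$ are powers of $4$.
\end{proof}

The map $G_u$ preserves $y-x$, and the first coordinate of $G_u(x,y)$ is
\begin{equation}\label{eq:first}
(1+F_u+H_u)\,x+H_u\,(y-x).
\end{equation}
Thus $G_u$ sends $(\xi,\xi+1)$ to $(g_u(\xi),g_u(\xi)+1)$, where
\[
g_u(\xi)=(1+F_u+H_u)\,\xi+H_u.
\]
Let $\mathcal G$ be the monoid of affine maps of $\bQ$ generated by the $g_u$, for $u$ as in Lemma~\ref{lem:available}. If $u$ represents an even sparse number $n$, then $g_u\in\mathcal G$, and \eqref{eq:rep} gives
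\begin{equation}\label{eq:FH}
F_u=-\frac n{Pz},\qquad H_u=\frac{E^3\gamma(n)}z.
\end{equation}

When the system vanishes, one of the maps $G_u$ has rank one. Its image depends on the whole computation, and we must move that image onto the kernel. The next lemma lets us do so without knowing the image.

\begin{lemma}\label{lem:move}
If the system vanishes, then for every $\xi\in\bQ$ there exists $g\in\mathcal G$ such that $g(\xi)=1/3$.
\end{lemma}

\begin{proof}
\emph{Step 1: $\mathcal G$ contains many translations.} Take words that represent the numbers $n_-$ and $n_+$ of Lemma~\ref{lem:equation}. By \eqref{eq:FH}, the corresponding elements of $\mathcal G$ are
\[
g_-(x)=-E^{-1}x+H,\qquad g_+(x)=-Ex+H,
\]
with the same $H>0$. Put $t=(1-E^{-1})H\ne0$. Then $g_-\circ g_+$ is the translation by $t$, and $g_+\circ g_-$ is the translation by $-Et$. As $-t=-Et+(E-1)t$, the monoid $\mathcal G$ contains all translations by elements of $t\bZ$. It follows that $g_-$ and $g_+$ are invertible in $\mathcal G$. Conjugation by them multiplies the amount of a translation by $-E^{-1}$ and $-E$. Since $E>1$ is a power of $2$, $\mathcal G$ contains all translations by elements of $t\,\bZ[1/2]$.

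\emph{Step 2: some element of $\mathcal G$ maps $\xi$ to $-1$.} Choose an odd integer $q\ge1$ such that both $q\xi/(Pz)$ and $q(\xi+1)/z$ belong to $t\,\bZ[1/2]$. We construct an even sparse number $n$ with
\begin{equation}\label{eq:cong}
n\equiv0\pmod q,\qquad z+E^3\gamma(n)\equiv0\pmod q.
\end{equation}
Let $\omega\ge1$ satisfy $2^\omega\equiv1\pmod q$, and let $a\ge1$ satisfy $z+E^3a\equiv0\pmod q$. Take any even sparse $n_0\in\bN$ with $\Odd(n_0)=\{\omega,2\omega,\dots,a\omega\}$. Then $\gamma(n_0)\equiv a\pmod q$. Now add ones to $n_0$, in positions that are distinct, sufficiently large multiples of $4\omega$. Each of them preserves sparseness, leaves $\gamma$ unchanged, and adds $1$ to the residue of the number modulo $q$. After fewer than $q$ additions, \eqref{eq:cong} holds.

Let $u$ represent $n$. By \eqref{eq:FH} and \eqref{eq:cong},
\[
g_u(\xi)+1=F_u\xi+(1+H_u)(\xi+1)
=-n\,\frac{\xi}{Pz}+\bigl(z+E^3\gamma(n)\bigr)\frac{\xi+1}z\in t\,\bZ[1/2].
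\]
So one of the translations of Step~1 maps $g_u(\xi)$ to $-1$.

\emph{Step 3: some element of $\mathcal G$ maps $-1$ to $1/3$.} Split the binary expansion of $4Pz$ into maximal runs of ones. This yields
\[
4Pz=(2^{p_1}-2^{p_0})+(2^{p_3}-2^{p_2})+\dots+(2^{p_{m-1}}-2^{p_{m-2}}),
\]
with $m$ even and $0<p_0<\dots<p_{m-1}$. Let $u$ be an admissible word with these marks and an even number of $X$'s. Then $g_u\in\mathcal G$ and $F_u=-4Pz/D=-4/3$. Hence $g_u(-1)=-1-F_u=1/3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:M}]
The matrices $A$ and $B$ are computable from the pair system. By Lemma~\ref{lem:pair}, it suffices to show that $\{A,B\}$ is mortal if, and only if, the system vanishes.

If $\{A,B\}$ is mortal, then $LuC=0$ for some admissible $u$ by Proposition~\ref{prop:embed}. The system then vanishes by Lemma~\ref{lem:zero}.

Conversely, assume that the system vanishes. Let $u$ represent the solution of \eqref{eq:main} given by Lemma~\ref{lem:equation}. By \eqref{eq:FH}, we have $1+F_u+H_u=0$. By \eqref{eq:first}, it follows that
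\[
G_u(x,y)=(y-x)\,(H_u,\ H_u+1).
\]
This available map sends $\bQ^2$ onto the line spanned by $(H_u,H_u+1)$. By Lemma~\ref{lem:move}, some available map sends that line onto the line spanned by $(1/3,4/3)$. The available map $(x,y)\mapsto(4x,y)$ sends the latter onto the line spanned by $(1,1)$, which is the kernel of $G_u$. Hence the zero map is available, and $\{A,B\}$ is mortal.
\end{proof}

\section{Open questions}\label{sec:open}

\subsection{Two three-by-three matrices}

Since $\pbM^2(2)$ is decidable, the least dimension in which mortality of pairs is undecidable is $3$ or $4$. We have not been able to determine which. Our construction does not extend to $\pbM^3(2)$: it needs two non-singular $3$-by-$3$ matrices to run the computation, whereas a mortal pair must contain a singular matrix.

This last case is closely tied to dimension $2$. For $d=2$, the projection $\Pi$ in the proof of Proposition~\ref{prop:embed} has rank one, so the converse of the first assertion of that proposition also holds. Thus $\pbM^3(2)$ includes zero reachability along admissible words for all $2$-by-$2$ instances that meet the hypotheses of the proposition.

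\subsection{Two-by-two matrices}

The problems $\pbZ^2(k)$ and $\pbM^2(k+1)$ are equivalent \cite{BB,CHHN}. By \cite{BB,QSDL}, they are decidable for $k=1$ and undecidable for $k=5798$. The present paper does not narrow this range. In particular, it leaves $\pbZ^2(2)$, $\pbR^2(2)$, and $\pbM^2(3)$ open.

\end{document}
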